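\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corr}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\TV}{TV}
\newcommand{\ext}{\mathsf{e}}
\newcommand{\SEP}{\mathsf{SEP}}
\newcommand{\gw}{\mathsf{w}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}

\title{Lower Bounds for Lipschitz Extension\\ from Random Partitions and Gaussian Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lipschitz extension modulus $\ext(M)$ of a metric space $M$ measures how much the Lipschitz constant of a Banach-valued function must grow when it is extended from a subset to all of $M$. Lee and Naor bounded it from above by the separation modulus $\SEP(M)$, which measures the quality of random partitions of $M$. We prove the converse inequality $\SEP(M)\le 24\,\ext(M)^2$, in which the exponent is optimal. Thus random partitions characterize Lipschitz extendability.

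For normed spaces we combine this with convex geometry, including a monotonicity argument that Kattis and Nikolov used for lower bounds in differential privacy. Every $n$-dimensional normed space has extension modulus $\Omega(n^{1/4})$, matching the Euclidean lower bound, and any better exponent for Euclidean space would hold for all norms. For extension from nets we determine the modulus of every normed space up to a constant factor. Up to logarithmic factors it is the square root of a Gaussian mean width.
\end{abstract}

\section{Introduction}

A real-valued Lipschitz function on a subset of a metric space extends to the whole space with the same Lipschitz constant. For vector-valued functions the constant may have to grow, and a basic problem of metric geometry is to understand by how much. The most widely applicable construction of extensions, due to Lee and Naor~\cite{LN}, averages over a random partition of the domain. In this work we ask whether such partitions are also necessary, and what the answer implies for normed spaces.

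All domains in this paper are metric spaces with at least two points in which closed balls are compact. This covers finite metric spaces and finite-dimensional normed spaces. The target spaces are arbitrary Banach spaces.

\begin{defn}
For a nonempty closed set $S\subseteq M$, let $\ext(M,S)$ be the infimum of those $L$ for which every $1$-Lipschitz map from $S$ to any Banach space has an $L$-Lipschitz extension to $M$. The \emph{extension modulus} of $M$ is $\ext(M)=\sup_S\ext(M,S)$.
\end{defn}

We describe a partition by the map that sends each point to the center of its cluster.

\begin{defn}
A \emph{random partition of radius $\Delta$} is a jointly measurable random map $c$ from $M$ to a fixed countable subset of $M$ such that $d(x,c(x))\le\Delta$ for all $x$. The \emph{separation modulus} $\SEP(M)$ is the infimum of those $\sigma$ for which, for every $\Delta>0$, some random partition of radius $\Delta$ satisfies
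\[
\Pr[c(x)\ne c(y)]\le\sigma\,\frac{d(x,y)}{\Delta}\qquad\text{for all }x,y\in M.
\]
\end{defn}

It is also common to bound the diameters of the clusters, which changes the modulus by a factor of at most two. Lee and Naor proved that $\ext(M)=O(\SEP(M))$. Lower bounds on $\ext(M)$ have been much harder to obtain than lower bounds on $\SEP(M)$, and have come from constructions tailored to particular spaces. This leaves two questions:
\begin{enumerate}
\item Is $\SEP(M)$ bounded by a function of $\ext(M)$, and if so, by which function?
\item How small can $\ext(X)$ be for an $n$-dimensional normed space $X$, and what feature of the unit ball forces it to be large?
\end{enumerate}
To our knowledge both have been open. We settle the first.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $M$,
\[
\sqrt{\SEP(M)/24}\;\le\;\ext(M)\;\le\;C\,\SEP(M).
\]
Moreover, the Hamming cube has $\ext(\{0,1\}^n)=\Theta(\sqrt n)$ and $\SEP(\{0,1\}^n)=\Theta(n)$.
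\end{theorem}

The right inequality is the theorem of Lee and Naor, and it is attained, up to constants, by $\ell_\infty^n$~\cite{Naor}. Our contribution is the left inequality, which is attained by the cube. So neither exponent can be improved. In particular, $\ext(M)$ is finite if and only if $\SEP(M)$ is.

For the second question we need a measure of the size of a norm. Let $g$ be a standard Gaussian vector in $\R^n$. For a symmetric convex body $K\subset\R^n$, put $\ell(K)=\E\|g\|_K$ and $\ell^*(K)=\ell(K^\circ)$. The latter is the Gaussian mean width of $K$.

\begin{defn}
The \emph{Gaussian width} of a normed space $X=(\R^n,\|\cdot\|)$ with unit ball $B$ is
\[
\gw(X)=\min\{\ell(TB):\ T\in GL_n,\ TB\subseteq B_2^n\}.
\]
Equivalently, it is the least value of $\ell^*(K)$ over linear images $K$ of the dual unit ball that contain the Euclidean ball $B_2^n$.
\end{defn}

An \emph{$r$-net} is a maximal set of points with pairwise distances at least $r$.

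\begin{theorem}\label{thm:normed}
The following hold, with absolute constants, for every $n$-dimensional normed space $X$:
\begin{align*}
\ext(X)&=\Omega\left(\max\left\{n^{1/4},\ \frac{\sqrt{\gw(X)}}{(\log 2n)^{5/4}}\right\}\right);\\
\ext(X)&=\Omega\left(\ext\bigl(\ell_2^{\lceil n/2\rceil}\bigr)\right).
\end{align*}
Moreover, every net $S\subset X$ satisfies $\ext(X,S)=\Theta\bigl(\sqrt{\SEP(X)}\bigr)$, and
\[
\Omega\left(\frac{\sqrt{\gw(X)}}{(\log 2n)^{5/4}}\right)\le\ext(X,S)\le O\left(\sqrt{\gw(X)}\right).
\]
\end{theorem}

The exponent $1/4$ was previously known for Euclidean space~\cite{MN}. For general norms the best known exponent was smaller, and for $\ell_3^n$ it was $1/6$~\cite{Naor}. The second bound shows that the optimal exponent for all norms equals the optimal exponent for the Euclidean norm. We also obtain
\begin{equation}\label{eq:lp}
\ext(\ell_p^n)=\Omega\left(n^{\max\{1/4,\;1/(2p)\}}\right),
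\end{equation}
which improves the earlier bounds for every $p\in(1,4)$ other than $p=2$.

Theorem~\ref{thm:normed} does not fully answer the second question, because we do not determine $\ext(\ell_2^n)$. It remains between $\Omega(n^{1/4})$ and $O(n^{1/2})$. The theorem does show that a better Euclidean lower bound cannot come from a net of the whole space.

The Gaussian width enters through the following estimate for partitions.

\begin{theorem}\label{thm:sep}
Every $n$-dimensional normed space $X$ satisfies
\[
\Omega\left(\frac{\gw(X)}{(\log 2n)^{5/2}}\right)\le\SEP(X)\le O(\gw(X)).
\]
\end{theorem}

We now outline the proofs. Our monotonicity argument for normed spaces follows the work of Kattis and Nikolov~\cite{KN} on private mean estimation over a convex body. They start from a lower bound for the cube and show that their problem only becomes easier on subsets and projections. They then use the $\ell$-position and the $MM^*$ estimate to locate a hard instance in every body of large Gaussian width.

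In our problem, a Lipschitz extension yields a private mechanism. Extend the map that sends each point of an $r$-net to its Dirac measure, with Lipschitz constant $L$ in the transportation norm. Distinct net points are far apart, so the extension is $O(L/r)$-Lipschitz in total variation. It also keeps a constant amount of mass within distance $O(Lr)$ of its argument. After a cutoff we have a randomized way to report a point, with error $O(Lr)$, that barely distinguishes nearby inputs. Correlated sampling turns this into a random partition, and the two factors of $L$ explain the square in Theorem~\ref{thm:main}.

In a normed space such a mechanism amounts to adding noise, as in $(0,\delta)$-differential privacy, and the argument parallels that of~\cite{KN}. We prove monotonicity under subspaces and quotients, start from an isoperimetric bound for coordinate directions, and use the $MM^*$ estimate to find a subspace on which that bound nearly matches Gaussian noise.

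\subsection{Prior Work}

Johnson, Lindenstrauss and Schechtman~\cite{JLS} proved $\ext(X)=O(n)$ for all $n$-dimensional $X$. Lee and Naor~\cite{LN} related extension to partitions and obtained $\ext(\ell_2^n)=O(\sqrt n)$. Mendel and Naor~\cite{MN}, building on Kalton~\cite{Kalton}, proved $\ext(\ell_2^n)=\Omega(n^{1/4})$.

The closest work to ours is Naor's monograph~\cite{Naor}. It gives the first bound of the form $\ext(X)\ge n^{c}$ for all norms, with an absolute constant $c>0$. It shows that $\SEP(\ell_p^n)=\Theta(n^{\max\{1/2,1/p\}})$, and it bounds $\SEP(X)$ from below by volume, extending an argument of Charikar et al.~\cite{CCGGP}. The exponents it records for lower bounds on $\ext(\ell_p^n)$ are
\[
\tfrac1p-\tfrac12\ \ (1\le p\le\tfrac43),\qquad
\tfrac14\ \ (\tfrac43\le p\le2),\qquad
\tfrac1{2p}\ \ (2\le p\le3),\qquad
\tfrac12-\tfrac1p\ \ (p\ge3).
\]

Naor and Rabani~\cite{NR} showed that extension from $N$ points can cost $\Omega(\sqrt{\log N})$, improving on~\cite{JL,MM}. One of their arguments compares the transportation norm with the $\ell_1$ norm on a modified expander. We use the same comparison, on a net of an arbitrary space. Their bound also follows from Theorem~\ref{thm:main} applied to the cube.

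Theorem~\ref{thm:sep} can be deduced by combining Naor's volume bound with the work of Dadush, Nikolov, Talwar and Tomczak-Jaegermann~\cite{DNTT} on vector balancing, where the parameter $\gw(X)$ also appears. We give a direct proof from the $MM^*$ estimate, and make no claim of novelty for the underlying geometric inequality.

\section{Preliminaries}

We write $C$ for absolute constants that may differ between occurrences, $|\cdot|$ for the Euclidean norm of a vector, and $t_+=\max\{t,0\}$. The total variation distance $\TV$ is half the $L_1$ distance between two laws. Every point of $M$ is within distance $r$ of an $r$-net, and every ball contains finitely many net points. For a closed set $S$ we write $\rho(x)=d(x,S)$ and let $\pi(x)\in S$ be a nearest point to $x$. When $S$ is a net, we break ties by a fixed enumeration, so that $\pi$ is Borel.

\subsection{Convex Geometry}

The results in this subsection can be found in~\cite{Pisier,AGM}. We use the bound $\vol(B_p^n)^{1/n}\le Cn^{-1/p}$, and Urysohn's inequality in the form
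\begin{equation}\label{eq:urysohn}
\vol(K)^{1/k}\le C\,\ell^*(K)/k\qquad\text{for symmetric convex bodies }K\subset\R^k.
\end{equation}

\begin{theorem}[Figiel and Tomczak-Jaegermann, Pisier; $MM^*$ estimate]\label{thm:mm}
Every symmetric convex body in $\R^k$ has a linear image $K$, called its $\ell$-position, with $\ell(K)\,\ell^*(K)\le Ck\log 2k$.
\end{theorem}

\begin{theorem}[\cite{Milman}; Quotient of subspace]\label{thm:qs}
Every $n$-dimensional normed space has a quotient of a subspace, of dimension at least $n/2$, whose Banach--Mazur distance to Euclidean space is at most $C$.
\end{theorem}

By John's theorem, the unit ball of $X$ has a linear image $B\subseteq B_2^n$ for which $I_n=\sum_i\mu_ix_ix_i^\top$, with $x_i\in B$, $\mu_i\ge0$ and $\sum_i\mu_i=n$. The next lemma selects a basis from such a decomposition.

\begin{lemma}\label{lm:select}
Let $A=\sum_i\mu_iy_iy_i^\top$ be a finite sum, with $y_i\in\R^k$, $\mu_i\ge0$ and $\sum_i\mu_i=\mu$. If $A\succeq aI_k$ with $a>0$, then some $k$ of the $y_i$ form a matrix whose determinant has absolute value at least $(ka/(e\mu))^{k/2}$.
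\end{lemma}
\begin{proof}
By the Cauchy--Binet formula,
\[
a^k\le\det A=\sum_{|I|=k}\det(y_I)^2\prod_{i\in I}\mu_i\le\frac{\mu^k}{k!}\max_I\det(y_I)^2 .
\]
Now use $k!\ge(k/e)^k$.
\end{proof}

\subsection{Known Bounds}

The first tool is correlated sampling, as used by Kleinberg and Tardos~\cite{KT}.

\begin{lemma}\label{lm:sample}
Let $S\subseteq M$ be a net. For $x\in M$, let $p_x\colon S\to[0,\infty)$ vanish at points farther than $\Delta$ from $x$. Suppose that $\|p_x\|_1\ge m>0$ and $\|p_x-p_y\|_1\le\eta\,d(x,y)$ for all $x,y$. Then there is a random partition of radius $\Delta$ with $\Pr[c(x)\ne c(y)]\le(\eta/m)\,d(x,y)$.
\end{lemma}
\begin{proof}
Take a Poisson process of points $(z,h,t)\in S\times(0,\infty)^2$ whose intensity is counting measure times Lebesgue measure. Say that $x$ accepts a point if $h\le p_x(z)$. Let $c(x)$ be the first coordinate of the accepted point with the least $t$. Each $p_x$ is nonzero and finitely supported, so almost surely this defines $c(x)$ for all $x$. The map is jointly measurable because $p_x(z)$ is continuous in $x$.

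Among the points accepted by $x$ or by $y$, the earliest is accepted by both with probability $\|\min(p_x,p_y)\|_1/\|\max(p_x,p_y)\|_1\ge1-\|p_x-p_y\|_1/m$. In that case $c(x)=c(y)$.
\end{proof}

The second is the Lee--Naor theorem. Conventions about measurability vary, so we include a proof under ours. Note that $\SEP(M)\ge1/3$, since points at distance $3\Delta$ never share a center.

\begin{theorem}[\cite{LN}]\label{thm:ln}
$\ext(M)\le C\,\SEP(M)$.
\end{theorem}
\begin{proof}
Let $f$ be $1$-Lipschitz on $S$ and let $\sigma>\SEP(M)$. For $j\in\mathbb Z$ take a corresponding partition $c_j$ of radius $2^j$, and put $F_j(x)=\E f(\pi(c_j(x)))$. If $\rho(x)\le2^{j+2}$, then
\[
d(x,\pi(c_j(x)))\le6\cdot2^j\qquad\text{and so}\qquad\|F_j(x)-f(\pi(x))\|\le10\cdot2^j .
\]
Let $\theta_j$ equal $1$ at $2^j$, vanish at all other powers of two, and be linear in between. Define $F=f$ on $S$ and $F=\sum_j\theta_j(\rho)F_j$ elsewhere. Then $\|F(x)-f(\pi(x))\|\le20\rho(x)$.

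Suppose that $\rho(y)\le\rho(x)$. If $d(x,y)\ge\rho(x)/2$, the last bound gives $\|F(x)-F(y)\|\le85\,d(x,y)$. Otherwise, only the at most three indices with $\rho(x)/4<2^j<2\rho(x)$ contribute to
\[
F(x)-F(y)=\sum_j\theta_j(\rho(x))\bigl(F_j(x)-F_j(y)\bigr)+\sum_j\bigl(\theta_j(\rho(x))-\theta_j(\rho(y))\bigr)\bigl(F_j(y)-f(\pi(y))\bigr).
\]
For these indices $\|F_j(x)-F_j(y)\|\le14\cdot2^j\,\Pr[c_j(x)\ne c_j(y)]\le14\sigma\,d(x,y)$. Since $\theta_j$ is $2^{1-j}$-Lipschitz, the second sum has norm at most $60\,d(x,y)$.
\end{proof}

\section{Basic Properties of Extension and Separation}

From now on $X$ is an $n$-dimensional normed space with unit ball $B$. We first show that both moduli are monotone.

\begin{lemma}\label{lm:sub}
If $Y$ is a nonzero subspace of $X$, then $\ext(Y)\le\ext(X)$ and $\SEP(Y)\le2\,\SEP(X)$.
\end{lemma}
\begin{proof}
For the first claim, extend to $X$ and restrict to $Y$. For the second, restrict a partition of radius $\Delta$ to $Y$, and move each center to a nearest point of $Y$. The radius becomes at most $2\Delta$, and no additional pair is separated.
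\end{proof}

For quotients we average an extension over the fibers, in the spirit of Lindenstrauss~\cite{Lin}. We use an explicit measure in place of an invariant mean, so that no assumption on the target space is needed.

\begin{lemma}\label{lm:quot}
If $Y$ is a nonzero quotient of $X$, then $\ext(Y)\le\ext(X)$.
\end{lemma}
\begin{proof}
Let $Q\colon X\to Y$ be the quotient map, $N$ its kernel, and $s$ a linear right inverse. Fix $\varepsilon>0$. There is a random vector $W\in N$ with
\[
\TV(W+u,W)\le\varepsilon\|u\|\quad(u\in N),\qquad\TV(tW,W)\le\varepsilon\ln t\quad(t\ge1).
\]
Indeed, take $W=Re^U\gamma$, where $\gamma$ is a nondegenerate centered Gaussian in $N$, $U$ is independent and uniform on $[0,1/\varepsilon]$, and $R$ is large.

Let $f$ be $1$-Lipschitz on a closed set $S\subseteq Y$, and let $L>\ext(X)$. Extend $f\circ Q$ from $Q^{-1}(S)$ to an $L$-Lipschitz map $F$ on $X$. Every point of the fiber $Q^{-1}(y)$ is at distance $\rho(y)$ from the fiber over $\pi(y)$. Hence $F$ stays within $L\rho(y)$ of $f(\pi(y))$ on $Q^{-1}(y)$. It follows that
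\[
G(y)=\E\,F\bigl(sy+\rho(y)W\bigr)
\]
is well defined and extends $f$.

Take $y,y'$ with $\rho=\rho(y)\ge\rho'=\rho(y')$. Choose $v$ with $Qv=y'-y$ and $\|v\|=\|y'-y\|$, and put $u=s(y'-y)-v\in N$. The vector $H=\E F(sy+v+\rho W)$ satisfies $\|H-G(y)\|\le L\|v\|$. Both $H$ and $G(y')=\E F(sy+v+u+\rho'W)$ are averages over the fiber $Q^{-1}(y')$. They are equal if $\rho'=0$, and otherwise
\[
\|H-G(y')\|\le2L\rho'\,\TV(\rho W,\,u+\rho'W)\le2L\varepsilon\Bigl(\|u\|+\rho'\ln\frac{\rho}{\rho'}\Bigr)\le2L\varepsilon(\|s\|+2)\|y-y'\|.
\]
In the last step we used $\rho'\ln(\rho/\rho')\le\rho-\rho'$. Letting $\varepsilon\to0$ and $L\to\ext(X)$ proves the lemma.
\end{proof}

Next we replace partitions by additive noise. Let $\tau(X)$ be the infimum of those $\tau$ for which some random vector $\xi\in B$ satisfies
\begin{equation}\label{eq:noise}
\TV(\xi+v,\xi)\le\tau\|v\|\qquad\text{for all }v\in X.
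\end{equation}
Adding $(\tau/\delta)\xi$ to a sum of points of $B$ is then a $(0,\delta)$-differentially private mechanism with error at most $\tau/\delta$.

\begin{lemma}\label{lm:noise}
$\tau(X)\le\SEP(X)\le4\,\tau(X)$.
\end{lemma}
\begin{proof}
Let $c$ have radius $1$ and separation constant $\sigma$. Let $U$ be independent of $c$ and uniform on $RB$, and put $\xi=U-c(U)$. Except with probability $\sigma\|v\|$, we have $\xi+v=(U+v)-c(U+v)$. Also $\TV(U+v,U)\le n\|v\|/R$. So \eqref{eq:noise} holds with $\tau=\sigma+n/R$, and we let $R\to\infty$.

Conversely, given $\xi$ as in \eqref{eq:noise}, take a $1$-net and let $p_x$ be the law of $\pi(x+\xi)$. Lemma~\ref{lm:sample} applies with $\Delta=2$, $m=1$ and $\eta=2\tau$. This gives separation constant $4\tau$ at one radius, and dilations give all the others.
\end{proof}

We can now state the bound that plays the role of the cube in~\cite{KN}. It is a form of Naor's volume bound~\cite{Naor}.

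\begin{theorem}[Geometric Lower Bound]\label{thm:geom}
Let $x_1,\dots,x_k\in B$ be linearly independent, and let $D=\{b\in\R^k:\|\sum_ib_ix_i\|\le1\}$. Then
\[
\SEP(X)\ge\tfrac12\vol(D)^{-1/k}.
\]
\end{theorem}
\begin{proof}
Let $Y$ be the span of the $x_i$, identified with $\R^k$ through this basis. By Lemmas~\ref{lm:sub} and~\ref{lm:noise}, it is enough to show that $\tau(Y)\ge\vol(D)^{-1/k}$. Let $\xi\in D$ satisfy \eqref{eq:noise}. Add independent noise with a smooth density supported in $\varepsilon D$. This preserves \eqref{eq:noise}, and the resulting density $p$ is smooth and supported in $(1+\varepsilon)D$. The coordinate vectors have norm at most $1$, so $\|\partial_ip\|_1\le2\tau$ for each $i$. H\"older's inequality and the Gagliardo--Nirenberg inequality give
\[
\frac{1}{(1+\varepsilon)\vol(D)^{1/k}}\le\|p\|_{k/(k-1)}\le\prod_{i=1}^k\Bigl(\tfrac12\|\partial_ip\|_1\Bigr)^{1/k}\le\tau .
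\]
Let $\varepsilon\to0$.
\end{proof}

\begin{corr}[\cite{CCGGP,Naor}]\label{cor:sqrt}
$\SEP(X)=\Omega(\sqrt n)$ for every $X$, and $\SEP(\ell_p^n)=\Omega(n^{1/p})$.
\end{corr}
\begin{proof}
Use the position given by John's theorem. Lemma~\ref{lm:select} provides $n$ points of $B$ whose determinant is at least $e^{-n/2}$ in absolute value. For these points $\vol(D)\le e^{n/2}\vol(B_2^n)$. For $\ell_p^n$, use the standard basis.
\end{proof}

\section{Gaussian Width Lower Bounds for Separation}

In this section we prove Theorem~\ref{thm:sep}. The minimum defining $\gw(X)$ is attained, because the admissible maps $T$ form a bounded set and $\ell(TB)\to\infty$ as $T$ degenerates. We therefore assume that $B\subseteq B_2^n$ and $\E\|g\|=\gw(X)$. The first lemma records what optimality of this position means.

\begin{lemma}\label{lm:opt}
There is a matrix $A=\sum_i\mu_ix_ix_i^\top$, given by a finite sum with $x_i\in B$, $|x_i|=1$, $\mu_i\ge0$ and $\sum_i\mu_i=\gw(X)$, such that
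\begin{equation}\label{eq:subgrad}
\E\|Ug\|\ge\tr(AU)\qquad\text{for every }n\times n\text{ matrix }U.
\end{equation}
\end{lemma}
\begin{proof}
Put $\Phi(U)=\E\|Ug\|$. Let $\nu(g)$ be the gradient of the norm at $g$, which exists almost surely, and put $A=\E[\nu(g)g^\top]$. By dominated convergence, the convex function $\Phi$ is differentiable at $I_n$, with derivative $H\mapsto\tr(A^\top H)$. Since $\Phi$ is constant on the orthogonal group, $A$ is symmetric. The inequality $\|y\|\ge\langle\nu(g),y\rangle$ gives \eqref{eq:subgrad}, and $\langle\nu(g),g\rangle=\|g\|$ gives $\tr A=\gw(X)$.

Let $\Gamma$ be the compact set of Euclidean unit vectors in $B$. Suppose that $A$ is not in the convex cone generated by $\{xx^\top:x\in\Gamma\}$, which is closed. Then some symmetric $H$ has $\tr(AH)>0$ and $\langle x,Hx\rangle\le0$ on $\Gamma$. After subtracting a small multiple of $I_n$, we may assume that the latter inequality is strict. By compactness, $(I_n+tH)^{1/2}B\subseteq B_2^n$ for small $t>0$. But
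\[
\ell\bigl((I_n+tH)^{1/2}B\bigr)=\Phi\bigl((I_n+tH)^{-1/2}\bigr)=\gw(X)-\tfrac t2\tr(AH)+o(t),
\]
which contradicts minimality. So $A$ is in the cone, and taking traces gives $\sum_i\mu_i=\gw(X)$.
\end{proof}

The next lemma finds the subspace to which we apply Theorem~\ref{thm:geom}. As in~\cite{KN}, we put a body in $\ell$-position and control the effect of this change of coordinates by working on a suitable eigenspace.

\begin{lemma}\label{lm:section}
There are linearly independent $x_1,\dots,x_k\in B$ for which the body $D$ of Theorem~\ref{thm:geom} satisfies
\[
\vol(D)^{1/k}\le C(\log2n)^{5/2}/\gw(X).
\]
\end{lemma}
\begin{proof}
Write $\gw=\gw(X)$, and let $a_1\ge\dots\ge a_n\ge0$ be the eigenvalues of $A$. They sum to $\gw$, so some $k$ has $ka_k\ge\gw/(1+\ln n)$. Let $\Pi\colon\R^n\to\R^k$ give the coordinates along orthonormal eigenvectors for $a_1,\dots,a_k$. Then $\Pi A=\Lambda\Pi$, where $\Lambda$ is the diagonal matrix of these eigenvalues, and
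\[
\sum_i\mu_i(\Pi x_i)(\Pi x_i)^\top=\Lambda\succeq a_kI_k .
\]
By Lemma~\ref{lm:select}, some $k$ of the $x_i$ form the columns of an $n\times k$ matrix $J$ with
\begin{equation}\label{eq:det}
|\det(\Pi J)|^{1/k}\ge\sqrt{ka_k/(e\gw)} .
\end{equation}
In particular these columns are linearly independent, and $D=J^{-1}(B)$.

Choose $T\in GL_k$ so that $T^{-1}D$ is in $\ell$-position. By \eqref{eq:urysohn} and Theorem~\ref{thm:mm},
\begin{equation}\label{eq:vol}
\vol(D)^{1/k}\le|\det T|^{1/k}\,\frac{C\,\ell^*(T^{-1}D)}{k}\le|\det T|^{1/k}\,\frac{C\log2k}{\ell(T^{-1}D)} .
\end{equation}
For any orthogonal $k\times k$ matrix $V$, the vector $V\Pi g$ is standard Gaussian in $\R^k$. Thus \eqref{eq:subgrad} gives
\[
\ell(T^{-1}D)=\E\|JTV\Pi g\|\ge\tr(AJTV\Pi)=\tr(\Lambda\Pi JTV).
\]
For a suitable $V$, the right side is the sum of the singular values of $\Lambda\Pi JT$. By the inequality of arithmetic and geometric means,
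\[
\ell(T^{-1}D)\ge ka_k\,|\det(\Pi J)|^{1/k}\,|\det T|^{1/k}.
\]
When we substitute this into \eqref{eq:vol}, the determinant of $T$ cancels. With \eqref{eq:det} we get
\[
\vol(D)^{1/k}\le\frac{C\sqrt{\gw}\,\log2k}{(ka_k)^{3/2}}\le\frac{C(\log2n)^{5/2}}{\gw}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
The lower bound is Lemma~\ref{lm:section} combined with Theorem~\ref{thm:geom}.

For the upper bound we use truncated Gaussian noise. Write $\gw=\gw(X)$, let $\gamma$ be the standard Gaussian density, and put $q(z)=\gamma(z)\,(1-\|z\|/(2\gw))_+$. Then $q$ is supported in $2\gw B$ and $\int q\ge1-\E\|g\|/(2\gw)=1/2$. Since $|v|\le\|v\|$,
\[
\|q(\cdot-v)-q\|_1\le\|\gamma(\cdot-v)-\gamma\|_1+\frac{\|v\|}{2\gw}\le\Bigl(1+\frac1{2\gw}\Bigr)\|v\| .
\]
Normalize $q$ to a probability density and divide the resulting random vector by $2\gw$. This shows that $\tau(X)\le2\gw+1$. Finally, $\gw\ge\E|g|\ge\sqrt{2/\pi}$, and Lemma~\ref{lm:noise} applies.
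\end{proof}

\section{Extension from Nets and on the Hamming Cube}

In this section we prove the bounds that show our main inequality to be tight. The first refines the smoothing argument behind Bourgain's almost extension theorem~\cite{Bourgain,Begun}, by using the best available noise and then correcting the error at the net points.

\begin{lemma}\label{lm:net}
Every net $S\subset X$ satisfies $\ext(X,S)\le3+4\sqrt{\SEP(X)}$.
\end{lemma}
\begin{proof}
By scaling, assume that $S$ is a $1$-net. Let $f\colon S\to Z$ be $1$-Lipschitz, let $\xi$ and $\tau$ satisfy \eqref{eq:noise}, and put $R=\sqrt\tau$. Define
\[
F_0(x)=\E f(\pi(x+R\xi)).
\]
Fix a norm-one functional $z^*$ on $Z$, and extend $z^*\circ f$ to a $1$-Lipschitz function $\phi\colon X\to\R$. The function $\psi=\phi\circ\pi-\phi$ is bounded by $1$ in absolute value, and
\[
z^*(F_0(x))=\E\phi(x+R\xi)+\E\psi(x+R\xi).
\]
The first term is $1$-Lipschitz in $x$. The second is $(2\tau/R)$-Lipschitz by \eqref{eq:noise}. Hence $F_0$ is $(1+2\tau/R)$-Lipschitz.

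For $y\in S$ we have $\|F_0(y)-f(y)\|\le R+1$. The map
\[
F(x)=F_0(x)+\sum_{y\in S}\bigl(1-2\|x-y\|\bigr)_+\bigl(f(y)-F_0(y)\bigr)
\]
extends $f$. The summands are nonzero only on disjoint open balls, so the sum is $2(R+1)$-Lipschitz. Thus $F$ is $(3+4\sqrt\tau)$-Lipschitz, and Lemma~\ref{lm:noise} completes the proof.
\end{proof}

\begin{lemma}\label{lm:cube}
The Hamming cube satisfies $\ext(\{0,1\}^n)\le3\sqrt n+2$ and $\SEP(\{0,1\}^n)\ge n/25$.
\end{lemma}
\begin{proof}
Let $f$ be $1$-Lipschitz on $S$, fix $z_0\in S$, and put $\theta(x)=(1-\rho(x)/\sqrt n)_+$. Define $F(x)=\theta(x)f(\pi(x))+(1-\theta(x))f(z_0)$. For an edge $xy$,
\[
F(x)-F(y)=\theta(x)\bigl(f(\pi(x))-f(\pi(y))\bigr)+\bigl(\theta(x)-\theta(y)\bigr)\bigl(f(\pi(y))-f(z_0)\bigr).
\]
The first term vanishes unless $\rho(x)<\sqrt n$, and then its norm is at most $2\sqrt n+2$. The second has norm at most $n/\sqrt n$. This proves the first claim.

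For the second, take $\Delta=n/4$. A Hamming ball of this radius has at most $2^{0.82n}$ points. By the edge-isoperimetric inequality~\cite{Harper}, a set of $m$ points spans at most $\frac12m\log_2m$ edges. So every partition of radius $\Delta$ separates at least an $0.18$ fraction of the edges. In a random partition some edge is therefore separated with probability at least $0.18$, which forces $\sigma\ge0.18\,\Delta\ge n/25$.
\end{proof}

\section{From Separation to Extension}

Our lower bounds so far have concerned partitions. We now give the reduction that transfers them to Lipschitz extension.

\begin{lemma}\label{lm:reduction}
Let $S$ be an $r$-net in $M$, and let $L>\max\{1,\ext(M,S)\}$. Then there is a random partition of $M$, of radius $\Delta=4Lr$, such that
\[
\Pr[c(x)\ne c(y)]\le24L^2\,\frac{d(x,y)}{\Delta}\qquad\text{for all }x,y\in M.
\]
\end{lemma}
\begin{proof}
We begin with the target space. For $a\in\ell_1(S)$ with $\sum_za(z)=0$, define the transportation norm
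\[
\|a\|_Z=\sup\Bigl\{\sum_{z\in S}a(z)\phi(z):\ \phi\colon S\to\R\text{ bounded and $1$-Lipschitz}\Bigr\}.
\]
Let $Z$ be the space of those $a$ for which it is finite. Since $S$ is $r$-separated, the function $\phi=\frac r2\operatorname{sign}(a)$ is admissible, and so
\begin{equation}\label{eq:l1}
\|a\|_1\le\frac2r\,\|a\|_Z .
\end{equation}
The norm $\|\cdot\|_Z$ is lower semicontinuous with respect to convergence in $\ell_1$. Together with \eqref{eq:l1}, this shows that $Z$ is a Banach space.

Fix $z_0\in S$. The map $f(z)=\delta_z-\delta_{z_0}$ is $1$-Lipschitz from $S$ to $Z$, so it has an $L$-Lipschitz extension $F\colon M\to Z$. Consider the signed measures $\nu_x=F(x)+\delta_{z_0}$. They satisfy
\begin{equation}\label{eq:close}
\|\nu_x-\delta_{\pi(x)}\|_Z\le Lr,
\end{equation}
and hence, by \eqref{eq:l1},
\begin{equation}\label{eq:tv}
\|\nu_x\|_1\le1+2L\le3L,\qquad\|\nu_x-\nu_y\|_1\le\frac{2L}{r}\,d(x,y).
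\end{equation}

These measures may take negative values and may have mass far from $x$. To correct both defects, put
\[
\chi_x(z)=\Bigl(1-\frac{d(x,z)}{\Delta}\Bigr)_+,\qquad p_x(z)=\chi_x(z)\,|\nu_x(z)|.
\]
The function $\Delta\chi_x$ is bounded and $1$-Lipschitz. Using it as a test function in \eqref{eq:close}, we see that the cutoff keeps a constant amount of mass:
\[
\|p_x\|_1\ge\sum_{z\in S}\chi_x(z)\nu_x(z)\ge\chi_x(\pi(x))-\frac{Lr}{\Delta}\ge1-\frac1{4L}-\frac14\ge\frac12 .
\]
Next, $0\le\chi_x\le1$ and $|\chi_x-\chi_y|\le d(x,y)/\Delta$ pointwise. By \eqref{eq:tv},
\[
\|p_x-p_y\|_1\le\|\nu_x-\nu_y\|_1+\frac{d(x,y)}{\Delta}\,\|\nu_y\|_1\le\Bigl(\frac{2L}{r}+\frac{3}{4r}\Bigr)d(x,y)\le\frac{3L}{r}\,d(x,y).
\]
Lemma~\ref{lm:sample} now gives a partition of radius $\Delta$ that separates $x$ and $y$ with probability at most $(6L/r)\,d(x,y)=24L^2d(x,y)/\Delta$.
\end{proof}

Both main theorems now follow.

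\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $M$ has two distinct points, $\ext(M)\ge1$. Let $L>\ext(M)$. Given $\Delta>0$, apply Lemma~\ref{lm:reduction} to a net with $r=\Delta/(4L)$. This shows that $\SEP(M)\le24L^2$, and hence $\SEP(M)\le24\,\ext(M)^2$. The other inequality is Theorem~\ref{thm:ln}. For the cube, Lemma~\ref{lm:cube} gives
\[
n/25\le\SEP(\{0,1\}^n)\le24\,\ext(\{0,1\}^n)^2\le24(3\sqrt n+2)^2,
\]
which determines both moduli up to constants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normed}]
The first lower bound follows from Theorem~\ref{thm:main}, Corollary~\ref{cor:sqrt} and Theorem~\ref{thm:sep}. The bound \eqref{eq:lp} follows in the same way from both parts of Corollary~\ref{cor:sqrt}.

For the second lower bound, let $Y$ be the quotient of a subspace given by Theorem~\ref{thm:qs}. Lemmas~\ref{lm:sub} and~\ref{lm:quot} give $\ext(X)\ge\ext(Y)$. An isomorphism of distortion $C$ changes the extension modulus by a factor of at most $C$. So $\ext(Y)\ge\ext(\ell_2^{\dim Y})/C\ge\ext(\ell_2^{\lceil n/2\rceil})/C$, again by Lemma~\ref{lm:sub}.

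Finally, let $S\subset X$ be a net. Then $\ext(X,S)\ge1$, and Lemma~\ref{lm:reduction} produces a partition at one radius. Dilating it produces partitions at all radii, so $\SEP(X)\le24\,\ext(X,S)^2$. Lemma~\ref{lm:net} gives the matching upper bound. The estimates in terms of $\gw(X)$ then follow from Theorem~\ref{thm:sep}.
\end{proof}

\begin{thebibliography}{CCGGP98}
\small

\bibitem[AGM15]{AGM} S.~Artstein-Avidan, A.~Giannopoulos, and V.~D. Milman. \emph{Asymptotic Geometric Analysis, Part I}. American Mathematical Society, 2015.

\bibitem[Beg99]{Begun} B.~Begun. A remark on almost extensions of Lipschitz functions. \emph{Israel J. Math.}, 109, 1999.

\bibitem[Bou87]{Bourgain} J.~Bourgain. Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms. In \emph{Geometrical Aspects of Functional Analysis}, Lecture Notes in Math. 1267, 1987.

\bibitem[CCGGP98]{CCGGP} M.~Charikar, C.~Chekuri, A.~Goel, S.~Guha, and S.~Plotkin. Approximating a finite metric by a small number of tree metrics. In \emph{FOCS}, 1998.

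\bibitem[DNTT18]{DNTT} D.~Dadush, A.~Nikolov, K.~Talwar, and N.~Tomczak-Jaegermann. Balancing vectors in any norm. In \emph{FOCS}, 2018.

\bibitem[Har64]{Harper} L.~H. Harper. Optimal assignments of numbers to vertices. \emph{J. Soc. Indust. Appl. Math.}, 12, 1964.

\bibitem[JL84]{JL} W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemp. Math.}, 26, 1984.

\bibitem[JLS86]{JLS} W.~B. Johnson, J.~Lindenstrauss, and G.~Schechtman. Extensions of Lipschitz maps into Banach spaces. \emph{Israel J. Math.}, 54, 1986.

\bibitem[Kal04]{Kalton} N.~J. Kalton. Spaces of Lipschitz and H\"older functions and their applications. \emph{Collect. Math.}, 55, 2004.

\bibitem[KN16]{KN} A.~Kattis and A.~Nikolov. Lower bounds for differential privacy from Gaussian width. arXiv preprint, December 2016.

\bibitem[KT02]{KT} J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. \emph{J. ACM}, 49, 2002.

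\bibitem[Lin64]{Lin} J.~Lindenstrauss. On nonlinear projections in Banach spaces. \emph{Michigan Math. J.}, 11, 1964.

\bibitem[LN05]{LN} J.~R. Lee and A.~Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.}, 160, 2005.

\bibitem[Mil85]{Milman} V.~D. Milman. Almost Euclidean quotient spaces of subspaces of a finite-dimensional normed space. \emph{Proc. Amer. Math. Soc.}, 94, 1985.

\bibitem[MM16]{MM} K.~Makarychev and Y.~Makarychev. Metric extension operators, vertex sparsifiers and Lipschitz extendability. \emph{Israel J. Math.}, 212, 2016.

\bibitem[MN13]{MN} M.~Mendel and A.~Naor. Spectral calculus and Lipschitz extension for barycentric metric spaces. \emph{Anal. Geom. Metr. Spaces}, 1, 2013.

\bibitem[Nao24]{Naor} A.~Naor. \emph{Extension, Separation and Isomorphic Reverse Isoperimetry}. Memoirs of the European Mathematical Society, 2024.

\bibitem[NR17]{NR} A.~Naor and Y.~Rabani. On Lipschitz extension from finite subsets. \emph{Israel J. Math.}, 219, 2017.

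\bibitem[Pis89]{Pisier} G.~Pisier. \emph{The Volume of Convex Bodies and Banach Space Geometry}. Cambridge University Press, 1989.

\end{thebibliography}

\end{document}
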